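\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\MM{\mathcal M}
\def\DD{\mathcal D}
\def\KK{\mathcal K}
\def\inn{\mathrm{in}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title{Chaos in the St\o rmer problem at all low energies:\\ Non-vanishing of the Stokes constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a charged particle trapped by a magnetic dipole. When its speed $\eps$ is small, the motion is formally integrable to all orders in $\eps$. The evidence that it is nevertheless chaotic, which goes back to Dragt and Finn, has been numerical or formal. We prove that the trajectory which falls into the dipole crosses the equatorial plane at an angle asymptotic to $C_*\eps^{-1/8}e^{-3\sqrt3/(16\eps)}$ from the normal. The factor $C_*$ is a multiple of a Stokes constant, and we show that it is not zero. We deduce that every sufficiently low energy level contains horseshoes and has no non-constant real analytic first integral. Moreover, the topological entropy of the flow stays bounded away from zero as the energy tends to zero. The proofs need no computer.
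\end{abstract}

\tableofcontents

\section{Introduction}

To show that a specific mechanical system is chaotic, one usually finds two invariant manifolds that fail to coincide and builds a horseshoe out of the mismatch. If the system is analytic and combines a fast oscillation with a slow drift, the mismatch is smaller than every power of the ratio $\eps$ of the two time scales. Neither first order perturbation theory nor numerical integration can then settle the matter for all small $\eps$. Following Lazutkin \cite{La84}, one expects a formula
\[
d(\eps)\sim\Theta\,\eps^{p}e^{-c/\eps}.
\]
The numbers $p$ and $c$ can be read off from the complex singularities of the slow motion. The \emph{Stokes constant} $\Theta$ belongs to a nonlinear equation without parameters, the \emph{inner equation}. The formula has no dynamical consequences until one knows that $\Theta\ne0$.

The aim of this paper is to carry out this program for a charged particle in a dipole field. This is the basic model of the aurora and of the Van Allen belts. St\o rmer studied it from the beginning of the twentieth century \cite{St55}, and \cite{Br81} surveys its mathematical theory.

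Braun \cite{Br70} proved the existence of invariant tori of trapped orbits and analyzed the flow near the dipole. Dragt and Finn \cite{DF76} located homoclinic points numerically and argued from them that the problem is insoluble. Ziglin's method was used in \cite{AMY92,SK95} to exclude additional meromorphic integrals in the complex phase space. This does not produce chaotic real orbits on a given energy level. At low energy, the exponentially small jumps of the magnetic moment have been computed formally \cite{CRF78,Bi84}, and model maps based on them are used in the physics literature \cite{IKYI92}. To our knowledge it has remained open whether the low energy levels really contain chaotic motions. We prove that all of them do.

Our approach comes from the work of Baldom\'a, Capi\'nski, Guardia and Seara \cite{BCGS22} on the Hopf-zero singularity, which builds on \cite{BS08,BCS13}. There, two solutions of the inner equation are constructed by a fixed point argument, and their difference solves a linear equation. Hence $\Theta\neq0$ as soon as the two solutions are different, and this is verified with interval arithmetic. We show that the trajectory through the dipole has the same structure as their one-dimensional heteroclinic connection, although the inner equation is a different one. We replace the computer verification by a sign argument.

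\subsection{The St\o rmer problem and the trajectory through the dipole}

Let $(\rho,z)$ be coordinates in a meridian half plane and let $r^2=\rho^2+z^2$. Fix the canonical angular momentum, with the sign that allows trapping. In suitable units the motion is given by
\begin{equation}\label{eq:H}
H=\frac12\left(p_\rho^2+p_z^2\right)+\frac12U^2,\qquad U=\frac1\rho-\frac{\rho}{r^3}.
\end{equation}
The function $U$ is the azimuthal velocity, so the particle has speed $\eps$ on the level $H=\eps^2/2$. It vanishes on the field line $r^3=\rho^2$, whose length between the equator and the dipole is
\[
\ell=\int_0^1\sqrt{1+3x^2}\,dx=1+\frac{\log(2+\sqrt3)}{2\sqrt3}=1.380\dots
\]
For $\eps<1/4$ the level has a connected component $\MM_\eps$ of trapped orbits. It projects onto a crescent around this field line, with both tips at the dipole. We write
\[
b_*=\frac{3\sqrt3}{16}.
\]

\begin{theorem}\label{th:split}
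There is a constant $C_*>0$ with the following property. For small $\eps>0$, the set $\MM_\eps$ contains exactly one orbit $\Gamma_\eps$ along which $z/r^3$ grows, with positive derivative, from $0$ to $+\infty$. Its radial velocity on the plane $z=0$ satisfies
\[
\frac{|p_\rho|}{\eps}=C_*\,\eps^{-1/8}e^{-b_*/\eps}\,(1+o(1))\qquad\text{as }\eps\to0 .
\]
\end{theorem}

The orbit $\Gamma_\eps$ is St\o rmer's trajectory through the dipole, and its existence is classical (see \cite{St55,Br81}). What is new is the formula with $C_*\neq0$. The exponential rate and the power of $\eps$ agree with the formal predictions of \cite{CRF78,Bi84}. Our main result is the following.

\begin{theorem}\label{th:chaos}
For every sufficiently small $\eps>0$, the flow of \eqref{eq:H} has a compact invariant set $\KK_\eps\subset\MM_\eps$ of positive topological entropy, and
\[
\liminf_{\eps\to0}h_{\rm top}(\KK_\eps)\ \ge\ \frac{\sqrt3}{8\ell}\ >\ 0.156 .
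\]
Moreover, $\MM_\eps$ contains hyperbolic periodic orbits with transverse homoclinic orbits, and every real analytic first integral on $\MM_\eps$ is constant.
\end{theorem}

By Theorem \ref{th:split}, a slow particle cannot travel directly from one pole of the dipole to the other. It can, however, come back to the pole it left.

\begin{corollary}\label{cor:return}
There is a sequence $\eps_j\to0$ for which the orbit that leaves the dipole through $z<0$ is reflected once in $z>0$ and then falls back into the dipole.
\end{corollary}

\begin{remark}
The set $\KK_\eps$ meets the equator exponentially close to $\Gamma_\eps$ and its symmetric images. We make no claim about the Liouville measure of the chaotic orbits. We do not compute $C_*$ or the threshold for $\eps$.
\end{remark}

\subsection{The inner equation}

We use the orthogonal coordinates $a=\rho^2/r^3$ and $b=z/r^3$. If $B=r^{-3}\sqrt{1+3z^2/r^2}$ is the field strength, then $|\nabla a|=\rho B$, $|\nabla b|=B$ and
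\[
H=\tfrac12\left(\rho^2B^2p_a^2+B^2p_b^2+U^2\right),\qquad U=(1-a)/\rho .
\]
The variable $x=z/r$ is a function of $T=b/a^2$, because $T=x/(1-x^2)^2$. Therefore
\begin{equation}\label{eq:rhoB}
\rho=\frac{\rho_0(T)}{a},\quad B=a^3B_0(T),\qquad
\rho_0=(1-x^2)^{3/2},\quad B_0=\frac{\sqrt{1+3x^2}}{(1-x^2)^3}.
\end{equation}

On $\MM_\eps$ we introduce the components of the unit velocity vector,
\[
u=U/\eps,\qquad n=\rho Bp_a/\eps,\qquad v=Bp_b/\eps,\qquad W=u+in,
\]
so that $|W|^2+v^2=1$. We also define
\[
\alpha=\partial_a\rho,\qquad \beta=\partial_b\log B,\qquad \gamma=\partial_b\log(\rho\sqrt B),\qquad k=\rho\,\partial_a\log B .
\]
In the time $\tau$ given by $d\tau=\eps B\,dt$, Hamilton's equations become
\begin{equation}\label{eq:tau}
\begin{split}
\dot b&=v,\qquad \dot v=-\tfrac12\beta|W|^2+\gamma\re W^2+kvn,\\
\dot W&=\frac i\eps(1+\eps\alpha u)W+v\left(\tfrac12\beta W-\gamma\overline W\right)-ikv^2 .
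\end{split}
\end{equation}
The coefficients are evaluated at $(a,b)$, where $a$ is the solution close to $1$ of
\begin{equation}\label{eq:a}
a=1-\eps\rho(a,b)u .
\end{equation}
The system is reversible under $(b,W,v)\mapsto(b,\overline W,-v)$. It is symmetric under the reflection $(b,W,v)\mapsto(-b,W,-v)$.

Where $v>0$ we take $b$ as the independent variable. We complexify by treating $W^*=u-in$ as independent of $W$. With $X=(W,W^*)$ and $v=\sqrt{1-WW^*}$, we obtain the \emph{outer equation}
\begin{equation}\label{eq:outer}
\begin{split}
W'&=\phantom{-}\frac{i(1+\eps\alpha u)}{\eps v}W+\frac\beta2W-\gamma W^*-ikv,\\
W^{*\prime}&=-\frac{i(1+\eps\alpha u)}{\eps v}W^*+\frac\beta2W^*-\gamma W+ikv .
\end{split}
\end{equation}

The coefficients are singular at $T=\pm ib_*$, where $B_0$ vanishes. Put $b=ib_*+\eps s$ and let $\eps\to0$. By Lemma \ref{lem:coef} below, $2b_*\rho_0(ib_*)=1$. Hence \eqref{eq:a} gives $T=ib_*+\eps S+o(\eps)$ with $S=s+iu$, and the same lemma gives
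\[
\eps\alpha\to0,\qquad \eps\beta\to\frac1{4S},\qquad \eps\gamma\to\frac1{8S},\qquad \eps k\to-\frac{i}{4S}.
\]
Thus \eqref{eq:outer} converges to the \emph{inner equation}, locally uniformly for large $|s|$ and small $|X|$. In the variables $(u,n)$ it reads
\begin{equation}\label{eq:inner}
\frac{du}{ds}=-\frac nv,\qquad \frac{dn}{ds}=\frac uv+\frac{n+iv}{4S},\qquad v=\sqrt{1-u^2-n^2},\quad S=s+iu .
\end{equation}
We study it in the domains
\[
\DD^\pm_\kappa=\left\{s\in\mathbb C:\ \pm\re s+\tfrac12|\im s|\ge\kappa\right\}.
\]

\begin{theorem}\label{th:inner}
For large $\kappa$, equation \eqref{eq:inner} has holomorphic solutions $X^\pm_\inn=O(1/|s|)$ in $\DD_\kappa^\pm$. The limit
\[
\Theta=\lim_{s\to-i\infty}s^{-1/8}e^{is}\left(W^{*,+}_\inn(s)-W^{*,-}_\inn(s)\right)
\]
along the imaginary axis exists, and $\Theta\ne0$.
\end{theorem}

\section{Non-vanishing of the Stokes constant}

\subsection{Scheme of the method}

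The proof of Theorem \ref{th:inner} has two parts.
\begin{itemize}
\item Part 1 (Sections \ref{sec:nf}--\ref{sec:diff}) follows the scheme of \cite{BS08,BCGS22}. We construct the two solutions as fixed points. From the linear equation for their difference, we deduce that $\Theta=0$ only if they coincide. We treat the outer equation at the same time.
\item Part 2 (Section \ref{sec:positive}) shows that they do not coincide. Otherwise they would be holomorphic at infinity. In suitable variables the inner equation is quadratic, and its formal solution is given by a recursion with positive weights. This forces the series to diverge.
\end{itemize}
The link between a vanishing Stokes constant and a convergent formal solution is classical; see \cite{BGLP26} for a recent instance. Sign arguments were used for other inner equations in \cite{AM90,Su94}.

Theorem \ref{th:split} is proved in Section \ref{sec:formula}, apart from the uniqueness of $\Gamma_\eps$. That uniqueness, Theorem \ref{th:chaos} and Corollary \ref{cor:return} are proved in Section \ref{sec:chaos}. Throughout, $C$ denotes positive constants independent of $\eps$ and $\kappa$.

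\subsection{Bounds for the coefficients}\label{sec:nf}

For $|\im b|<b_*$, let $\delta=\delta(b)$ be the distance from $b$ to $\{\pm ib_*\}$. Let $\omega=\delta^{-1}$ if $\delta\le1$, and $\omega=\delta^{-5/4}$ if $\delta\ge1$. A subscript $0$ on a coefficient means that it is evaluated at $a=1$. In particular $\beta_0=B_0'/B_0$.

\begin{lemma}\label{lem:coef}
The functions $\rho_0$ and $B_0$ are even, holomorphic and free of zeros in the plane slit along $\pm i[b_*,\infty)$.
\begin{enumerate}
\item As $\zeta=T-ib_*\to0$, and for some $c_B\neq0$,
\[
\rho_0=\tfrac{8}{3\sqrt3}+O(|\zeta|^{1/2}),\qquad B_0=c_B\zeta^{1/4}\left(1+O(|\zeta|^{1/2})\right).
\]
As $T\to\infty$ with $|\arg T|\le\pi/4$, each of $T^{3/4}\rho_0$, $\frac12T^{-3/2}B_0$ and $\frac12\rho_0^2B_0$ is $1+O(|T|^{-1/2})$. All these expansions can be differentiated.
\item There is $c>0$ such that, for $|\im b|<b_*$ and $|a-1|\le c\min\{\delta,1\}$, the coefficients are holomorphic and bounded by constant multiples of
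\[
\begin{array}{c|ccccc}
 &\rho&\alpha&\beta&\gamma&k\\ \hline
\delta\le1&1&\delta^{-1/2}&\delta^{-1}&\delta^{-1}&\delta^{-1}\\
\delta\ge1&\delta^{-3/4}&\delta^{-3/4}&\delta^{-1}&\delta^{-3/2}&\delta^{-5/4}
\end{array}
\]
A derivative in $b$ costs a factor $\delta^{-1}$, and a derivative in $a$ costs a factor $\min\{\delta,1\}^{-1}$. For large real $b$ one has $\beta=\frac3{2b}+O(b^{-3/2})$.
\end{enumerate}
\end{lemma}

This lemma is proved in Appendix \ref{app:coef}.

The inner equation has the form \eqref{eq:outer} with $b=s$, $\eps=1$, $\alpha=0$, $\beta=2\gamma=1/(4S)$ and $k=-i/(4S)$. In this \emph{inner case} we set $\delta=|s|$, $\omega=1/|s|$ and $B_0=s^{1/4}$, and the subscript $0$ means that $S$ is replaced by $s$. The next two results cover both cases. Let
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
J=\frac12\begin{pmatrix}0&-i\\ i&0\end{pmatrix},\quad
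\mathbf 1=\begin{pmatrix}1\\1\end{pmatrix}.
\]

\begin{lemma}\label{lem:nf}
The change $X=\eps k_0\mathbf 1+(\mathrm{Id}+\eps\gamma_0J)Y$ transforms \eqref{eq:outer} into
\begin{equation}\label{eq:Y}
Y'=\left(\frac i\eps\sigma+\frac{\beta_0}2\right)Y+N(b,Y).
\end{equation}
For every $L>0$ there are $\kappa_L$ and $C_L$ such that, for $\delta\ge\kappa_L\eps$ and $|Y|\le L\eps\omega$, the function $N$ is holomorphic and
\[
|N(b,0)|\le C\eps\omega/\delta,\qquad |\partial_YN(b,Y)|\le C_L\,\eps/\delta^2 .
\]
The constant $C$ does not depend on $L$.
\end{lemma}

\begin{proof}
In this region $|X|=O(\eps\omega)=O(1/\kappa_L)$ is small. By Lemma \ref{lem:coef}, equation \eqref{eq:a} is solved by contraction, and
\[
|a-1|\le C\eps|\rho_0||X|,\qquad |\partial_Xa|\le C\eps|\rho_0|.
\]
Write \eqref{eq:outer} as
\[
X'=\left(\frac i\eps\sigma+\frac{\beta_0}2-\gamma_0\sigma_1\right)X-ik_0\sigma\mathbf 1+R(b,X),\qquad R(b,0)=0 .
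\]
The terms of $R$ come from $1/v-1$, from $\alpha$, from $\beta-\beta_0$ and $\gamma-\gamma_0$, from $k-k_0$, and from $k(v-1)$. Up to constants, their derivatives in $X$ are bounded respectively by
\[
\frac{|X|^2}{\eps},\qquad \frac{|X|}{\max\{\delta^{1/2},\delta^{3/4}\}},\qquad
\frac{\eps|\rho_0||X|}{\delta\min\{\delta,1\}},\qquad
\frac{\eps|\rho_0|\omega}{\min\{\delta,1\}},\qquad \omega|X| .
\]
Each of these is $O(\eps/\delta^2)$. In the inner case the same conclusion follows from $\partial_X(1/S)=O(|s|^{-2})$.

Since $i(\sigma J-J\sigma)=\sigma_1$, substitution gives
\[
(\mathrm{Id}+\eps\gamma_0J)N=-\eps\left(\gamma_0^2\sigma_1+\gamma_0'\right)JY+\eps\left(\tfrac12\beta_0k_0-\gamma_0k_0-k_0'\right)\mathbf 1+R .
\]
Both bounds follow from this identity.
\end{proof}

\subsection{Existence of the solutions}

For the outer equation we use the half strips
\[
\Pi^\pm_\kappa=\{b:\ \pm\re b\ge0,\ |\im b|\le b_*-\kappa\eps\}.
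\]

\begin{proposition}\label{prop:exist}
There are $L$ and $\kappa_0$ such that, for small $\eps$, equation \eqref{eq:Y} has holomorphic solutions $Y^\pm$ in $\Pi^\pm_{\kappa_0}$ with $|Y^\pm|\le L\eps\omega$. In the inner case the same holds in $\DD^\pm_{\kappa_0}$. On each horizontal half line of its domain, $Y^\pm$ is the only solution that is $O(\omega)$ as $\re b\to\pm\infty$.
\end{proposition}

\begin{proof}
We consider the sign $+$. Take the Banach space of functions that are continuous in the domain and holomorphic in its interior, with the norm $\sup|Y|/(\eps\omega)$. Define
\[
\mathcal F(Y)(b)=-\int_0^\infty\left(\frac{B_0(b)}{B_0(b+t)}\right)^{1/2}e^{-i\sigma t/\eps}\,N\big(b+t,Y(b+t)\big)\,dt .
\]
Its fixed points solve \eqref{eq:Y}.

In both domains $\delta(b+t)$ is comparable to $\delta(b)+t$. Also, $|B_0|$ is comparable to an increasing function of $\delta$. Hence the kernel is bounded, and
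\[
\int_0^\infty\frac{\omega}{\delta}(b+t)\,dt\le C\omega(b),\qquad
\int_0^\infty\frac{\eps\omega}{\delta^2}(b+t)\,dt\le\frac{C}{\kappa_0}\,\omega(b).
\]
By Lemma \ref{lem:nf}, $\|\mathcal F(0)\|\le C_1$ with $C_1$ independent of $L$. On the ball of radius $L$, the Lipschitz constant of $\mathcal F$ is at most $CC_L/\kappa_0$. Take $L=2C_1$, and then $\kappa_0$ large. Then $\mathcal F$ is a contraction of this ball.

The difference $\Delta$ of two solutions that are $O(\eps\omega)$ satisfies
\begin{equation}\label{eq:diff}
\Delta'=\left(\frac i\eps\sigma+\frac{\beta_0}2+K\right)\Delta,\qquad |K|\le C\eps/\delta^2,
\end{equation}
where $K$ is the average of $\partial_YN$ over the segment that joins them. On a horizontal half line, $B_0^{-1/2}e^{-i\sigma b/\eps}\Delta$ therefore solves a linear system with integrable coefficients. It tends to zero, so it vanishes identically. This proves uniqueness.
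\end{proof}

We denote the corresponding solutions in the original variables by $X^\pm$ and $X^\pm_\inn$. Uniqueness has three consequences.
\begin{itemize}
\item For real $b$ one has $W^{*,\pm}=\overline{W^\pm}$. Thus $X^+$ is a real orbit with $v>0$ and $b\to+\infty$. This is $\Gamma_\eps$.
\item The symmetries of \eqref{eq:tau} give $W^-(b)=W^{*,+}(-b)$ and $W^{*,-}(b)=W^+(-b)$.
\item Equation \eqref{eq:inner} is invariant under $(s,u,n)\mapsto(-s,-u,n)$, and so
\begin{equation}\label{eq:sym}
u^-_\inn(s)=-u^+_\inn(-s),\qquad n^-_\inn(s)=n^+_\inn(-s).
\end{equation}
\end{itemize}

\subsection{The linear equation for the difference}\label{sec:diff}

Both solutions are defined on part of the imaginary axis. Let $\Delta=Y^+-Y^-$ and $Z(y)=B_0(iy)^{-1/2}\Delta(iy)$. By \eqref{eq:diff},
\begin{equation}\label{eq:Z}
\frac{dZ}{dy}=\left(-\frac{\sigma}{\eps}+iK\right)Z .
\end{equation}
We use the following form of Levinson's theorem, which is proved in Appendix \ref{app:lev}.

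\begin{lemma}\label{lem:lev}
Consider \eqref{eq:Z} on an interval with endpoints $-\infty\le y_-<y_+<\infty$. Assume that $\eta=\int|K|\,dy$ is smaller than an absolute constant. Then there is a basis of solutions
\[
E_1(y)=e^{-y/\eps}\big((1,0)+O(\eta)\big),\qquad E_2(y)=e^{y/\eps}\big((0,1)+O(\eta)\big),
\]
where the implied constants are absolute. Moreover, $e^{-y/\eps}E_2(y)\to(0,1)$ as $y\to y_-$.
\end{lemma}

In the inner case we apply the lemma on $(-\infty,-\kappa]$ with $\kappa\ge2\kappa_0$ large, so that $\eta=O(1/\kappa)$. Since $Z$ is bounded, it is a multiple of $E_2$. The variables $X$ and $Y$ differ by an affine map whose linear part is $\mathrm{Id}+O(1/|s|)$. Hence the limit $\Theta$ of Theorem \ref{th:inner} exists, and $Z=\Theta E_2$. In particular, the second component of the inner difference satisfies
\begin{equation}\label{eq:innerdiff}
|\Delta_{\inn,2}(-i\kappa)|=|\Theta|\,\kappa^{1/8}e^{-\kappa}\big(1+O(1/\kappa)\big).
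\end{equation}
If $\Theta=0$, then $X^+_\inn=X^-_\inn$ on the negative imaginary axis.

\subsection{The two inner solutions are different}\label{sec:positive}

Assume that $\Theta=0$. The set $\DD^+_{\kappa_0}\cap\DD^-_{\kappa_0}$ has a lower and an upper component. The two solutions agree on the lower one by the identity theorem, and then on the upper one by \eqref{eq:sym}. The complement of $\DD^+_{\kappa_0}\cup\DD^-_{\kappa_0}$ is bounded. Therefore \eqref{eq:inner} has a solution $(u,n)$ that is holomorphic at $s=\infty$ and vanishes there.

The function $S=s+iu$ is then a local coordinate at infinity. Put $m=v-in$. From \eqref{eq:inner} and $u^2+n^2+v^2=1$ we obtain
\[
\frac{dS}{ds}=\frac mv,\qquad \frac{dv}{ds}=-\frac{inm}{4Sv},\qquad
\frac{dm}{ds}=\frac1v\left(\frac{m^2}{4S}-iu\right).
\]
Consider $P=m^2$ and $q=iu$ as functions of $S$. Then
\[
\frac{dP}{dS}=\frac{P}{2S}-2q,\qquad \frac{dq}{dS}=-\frac{in}{m}.
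\]
Moreover $P+2inm=v^2+n^2=1+q^2$. We arrive at the quadratic system
\begin{equation}\label{eq:quadratic}
q=\frac{P}{4S}-\frac12\frac{dP}{dS},\qquad P=1+q^2+2P\,\frac{dq}{dS}.
\end{equation}

The function $P$ is holomorphic at infinity and $P(\infty)=1$. By \eqref{eq:quadratic}, its coefficient of $S^{-1}$ vanishes. Its coefficient of $S^{-j}$ is a sum of products of two coefficients whose indices add up to $j-2$. Hence only even powers occur, and we can write
\[
P=\sum_{l\ge0}(-1)^lP_l\,S^{-2l},\qquad q=\sum_{l\ge0}(-1)^lc_lP_l\,S^{-2l-1},\qquad c_l=l+\tfrac14,
\]
with $P_0=1$. Insert these series in the second equation of \eqref{eq:quadratic} and symmetrize. This gives
\begin{equation}\label{eq:rec}
P_{l+1}=\sum_{j+p=l}\Big[(2j+1)c_j+(2p+1)c_p-c_jc_p\Big]P_jP_p .
\end{equation}
For instance, $P_1=7/16$.

Since $2j+1>2c_j$, the bracket in \eqref{eq:rec} is larger than
\[
2c_j^2+2c_p^2-c_jc_p\ \ge\ \tfrac32\left(c_j^2+c_p^2\right).
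\]
By induction, all the $P_l$ are positive. Keeping only the term $j=l$, $p=0$, we find $P_{l+1}\ge l^2P_l$. So the series of $P$ has zero radius of convergence, which is a contradiction. Thus $\Theta\ne0$, and Theorem \ref{th:inner} is proved. \qed

\section{The asymptotic formula}\label{sec:formula}

Let
\[
w_0=W^+(0),\qquad d=|w_0-\overline{w_0}|=2|\im w_0| .
\]
On the plane $z=0$ the vector $\nabla a$ is radial, so $|p_\rho|/\eps=d/2$ for the orbit $\Gamma_\eps$. We fix a large $\kappa\ge2\kappa_0$ and put $y_1=b_*-\kappa\eps$. In this section $o(1)$ refers to $\eps\to0$ with $\kappa$ fixed, while the constants in $O(1/\kappa)$ are independent of $\kappa$ and $\eps$.

\medskip\noindent\textbf{Step 1. Matching.}
On the half lines $s=-i\kappa\pm t$, $t\ge0$, the functions $X^\pm(ib_*+\eps s)$ are bounded by $C/|s|$. They solve equations that converge locally uniformly to \eqref{eq:inner}. By the Arzel\`a--Ascoli theorem and the uniqueness in Proposition \ref{prop:exist}, they converge to $X^\pm_\inn$. The change of Lemma \ref{lem:nf} also converges to its inner version. Hence $\Delta(iy_1)\to\Delta_\inn(-i\kappa)$. By \eqref{eq:innerdiff} and Lemma \ref{lem:coef},
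\begin{equation}\label{eq:top}
|Z_2(y_1)|=|c_B|^{-1/2}|\Theta|\,\eps^{-1/8}e^{-\kappa}\big(1+O(1/\kappa)+o(1)\big).
\end{equation}

\medskip\noindent\textbf{Step 2. Descent to the real axis.}
On $[-y_1,y_1]$ we have $\int|K|\,dy\le C/\kappa$. By Lemma \ref{lem:lev} we can write $Z=A_1E_1+A_2E_2$ with constants $A_1$, $A_2$. At both endpoints $|Z|\le C\eps^{-1/8}$, and so
\[
|A_1|+|A_2|\le C\eps^{-1/8}e^{-y_1/\eps}.
\]
The term $A_1E_1(y_1)$ is therefore exponentially small, and \eqref{eq:top} gives
\[
|A_2|=|c_B|^{-1/2}|\Theta|\,\eps^{-1/8}e^{-b_*/\eps}\big(1+O(1/\kappa)+o(1)\big).
\]

\medskip\noindent\textbf{Step 3. Evaluation at the equator.}
Since $B_0(0)=1$ and $\gamma_0(0)=0$,
\[
Z(0)=X^+(0)-X^-(0)=(w_0-\overline{w_0})\,(1,-1).
\]
On the other hand, $Z(0)=(A_1,A_2)+O\big((|A_1|+|A_2|)/\kappa\big)$. Thus $|A_1|+|A_2|\le Cd$ and $|A_2|=d\,(1+O(1/\kappa))$. We let first $\eps\to0$ and then $\kappa\to\infty$, and conclude that
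\begin{equation}\label{eq:d}
d=|c_B|^{-1/2}|\Theta|\,\eps^{-1/8}e^{-b_*/\eps}\,(1+o(1)).
\end{equation}
This is the formula of Theorem \ref{th:split}, with $C_*=\frac12|c_B|^{-1/2}|\Theta|>0$.

\section{Chaotic motions}\label{sec:chaos}

Orbits close to $\Gamma_\eps$ are reflected near the dipole after a very large number of gyrations. This twisting is known from \cite{Br70,DF76}, and it plays the same role as in Moser's treatment of the Sitnikov problem \cite{Mo73}. We need a version that is uniform in $\eps$ and valid at the exponentially small distance $d$.

\subsection{The return map}

We parameterize the section $\{b=0,\ v>0\}$ by $W$. If the orbit of $W$ comes back to $b=0$, we denote by $F(W)$ the value of $u+in$ at that moment. By the reflection symmetry, the iterates of $F$ describe the successive crossings of the equator.

\begin{proposition}\label{prop:twist}
For small $\eps$, the map $F$ is defined, analytic and injective for $0<|W-w_0|\le\eps^{10}$. The return time, measured in $t$, is $(2\ell+o(1))/\eps$. There are a constant $c_\Phi>0$ and a continuous real function $\Phi$ such that
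\[
F(W)-\overline{w_0}=(1+o(1))\,e^{i\Phi(W)}(W-w_0),\qquad
\Phi(W)=\frac{c_\Phi+o(1)}{\eps\,|W-w_0|^{4/3}} .
\]
The terms $o(1)$ are real and tend to zero with $\eps$, uniformly in $W$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Motion near $\Gamma_\eps$.}
Let $W(b)$ be a real solution of \eqref{eq:outer} on a subinterval of $[0,\infty)$ where $D=W-W^+$ satisfies $0<|D|\le2\sqrt\eps$. Then $|W|\le3\sqrt\eps$. By Lemma \ref{lem:coef}, the following holds on this disc.
\begin{itemize}
\item The real function $\Omega=(1+\eps\alpha u)/(\eps v)$ equals $1/\eps+O(1)$. Its Lipschitz constant in $W$ is $O(\eps^{-1/2})$.
\item The functions $(\beta-\beta_0)W$, $(\gamma-\gamma_0)\overline W$ and $kv$ have Lipschitz constants $O(\sqrt\eps\,\delta^{-5/4})$.
\end{itemize}
Since $|W^+|\le C\eps\delta^{-5/4}$, subtracting the equations for $W$ and $W^+$ gives
\[
D'=\left(i\Omega+\tfrac12\beta_0\right)D-\gamma_0\overline D+O\big(\sqrt\eps\,\delta^{-5/4}|D|\big).
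\]
Write $D=\sqrt{B_0}\,e^{\lambda+i\phi}$. Then
\[
\phi'=1/\eps+O(1),\qquad \lambda'=-\gamma_0\cos2\phi+O(\sqrt\eps\,\delta^{-5/4}).
\]
We have $\cos2\phi=\frac\eps2(\sin2\phi)'+O(\eps)$, and both $\gamma_0$ and $\gamma_0'$ are integrable. Integrating by parts, we see that $\lambda$ varies by $O(\sqrt\eps)$. Thus
\begin{equation}\label{eq:adiab}
|D|^2/B_0\ \text{ is constant up to a factor }1+O(\sqrt\eps).
\end{equation}

Now let $\mu=|D(0)|\in(0,\eps^{10}]$. The function $B_0$ increases from $1$ to $\infty$ on $[0,\infty)$, so we can define $b_1$ by $\mu^2B_0(b_1)=\eps$. By Lemma \ref{lem:coef}, $b_1^{-1/4}\le\eps^3$. By \eqref{eq:adiab} the orbit reaches $b=b_1$, and there
\[
I_1:=|W|^2=\eps\,(1+O(\sqrt\eps)).
\]
Meanwhile $\arg D$ has increased by $O(b_1/\eps)$. The elapsed time is
\[
\int_0^{b_1}\frac{db}{\eps Bv}=\frac{1+o(1)}{\eps}\int_0^\infty\frac{db}{B_0}=\frac{\ell+o(1)}\eps .
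\]

\medskip\noindent\textbf{Step 2. The reflection.}
Put $I=|W|^2=1-v^2$. Follow the orbit of \eqref{eq:tau} for as long as $b\ge b_1$ and $I\ge\eps/2$. We have
\[
\dot I=\beta vI-2\gamma v\re W^2-2kv^2n .
\]
Lemma \ref{lem:coef} and the bound $b^{-1/4}\le\eps^3$ give
\begin{equation}\label{eq:mirror}
\begin{gathered}
\dot v=-\frac{3I}{4b}\big(1+O(\eps^2)\big),\qquad
\frac{d}{d\tau}\arg W=\frac1\eps+O(1),\\
\left|\frac{d}{d\tau}\log\frac{I}{b^{3/2}}\right|\le C\eps^{-1/2}b^{-5/4}|\dot b| .
\end{gathered}
\end{equation}
Hence $v$ decreases strictly, and $b$ has at most one turning point. Integrating the last inequality, we obtain
\[
I=I_1(b/b_1)^{3/2}\big(1+O(\eps^2)\big).
\]
It follows that the condition $I\ge\eps/2$ does not fail while $b\geq b_1$. Also $b$ is bounded, because $I\le1$, and so $\dot v$ stays below a negative constant. The orbit therefore returns to $b=b_1$, with $v<0$ and $I=I_1(1+O(\eps^2))$.

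Define
\[
b_2=b_1I_1^{-2/3}=(2\mu^2)^{-2/3}(1+o(1)).
\]
Then $b=b_2I^{2/3}(1+o(1))$ along this piece of orbit. By \eqref{eq:mirror}, its duration in $\tau$ is
\[
(1+o(1))\int\frac{4b}{3I}\,|dv|=(1+o(1))\,\frac43\,b_2\int_{-1}^1(1-v^2)^{-1/3}\,dv .
\]
The increment of $\arg W$ is therefore $(c_\Phi+o(1))\,\eps^{-1}\mu^{-4/3}$, where
\[
c_\Phi=\tfrac43\,2^{-2/3}\int_{-1}^1(1-v^2)^{-1/3}\,dv .
\]
The duration in $t$ is
\[
\int\frac{d\tau}{\eps B}\le\frac C\eps\int\frac{|dv|}{b^{1/2}I}\le C\eps^{-2}b_1^{-1/2}=o(1).
\]

\medskip\noindent\textbf{Step 3. The way back.}
Reverse time on the remaining part of the orbit. Then $\overline W$ solves \eqref{eq:outer}, and $|\overline W-W^+|=\sqrt\eps\,(1+O(\sqrt\eps))$ at $b=b_1$. Apply Step 1 from $b_1$ down to $0$. The orbit reaches the equator after a time $(\ell+o(1))/\eps$, and
\[
|F(W)-\overline{w_0}|=\mu\,(1+O(\sqrt\eps)).
\]
The crossing is transverse, so $F$ is analytic. It is injective because it is a first return map.

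To define $\Phi$, follow continuously the arguments of $W-W^+$, of $W$ and of $W-\overline{W^+}$ along the three pieces. At the two junctions these arguments differ by small angles, and we take the nearest determination. The total increment $\Phi$ depends continuously on the initial point. The first and third pieces contribute $O(b_1/\eps)=o(b_2/\eps)$. This proves the formula for $\Phi$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:split}]
It remains to prove uniqueness. Suppose that an orbit has $v>0$ and $b\to+\infty$. Using $|W|\le1$, equation \eqref{eq:outer} and Lemma \ref{lem:coef}, we get $(b^{-3/4}|W|)'=O(b^{-2})$ almost everywhere. Integrating from infinity gives $|W|=O(b^{-1/4})$, and so $D\to0$. As $B_0\to\infty$, this contradicts \eqref{eq:adiab} unless $D\equiv0$.
\end{proof}

\subsection{The horseshoe}

\begin{proof}[Proof of Theorem \ref{th:chaos}]
By \eqref{eq:d} we have $0<2d<\eps^{10}$ for small $\eps$. In the coordinate $\xi=(W-w_0)/(\overline{w_0}-w_0)$, Proposition \ref{prop:twist} says that, for $0<|\xi|\le2$,
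\[
F(\xi)=1+(1+o(1))\,e^{i\Phi}\xi,\qquad \Phi=(1+o(1))\,\Lambda|\xi|^{-4/3},\qquad \Lambda=\frac{c_\Phi}{\eps\,d^{4/3}} .
\]
We use the method of stretching along paths \cite{KY01,PZ04}. Let
\[
Q=\left\{\im\xi\ge0,\quad \tfrac34\le|\xi|\le\tfrac54,\quad \tfrac12\le|\xi-1|\le\tfrac32\right\}.
\]
This is a topological rectangle contained in the open upper half plane. By a \emph{crossing} we mean a path in $Q$ that joins the sides $|\xi|=\frac34$ and $|\xi|=\frac54$.

On $Q$ we have $0.7\le|F(\xi)-1|\le1.3$, and $\theta=\arg\xi+\Phi$ is a continuous argument of $F(\xi)-1$. On the side $|\xi|=\frac34$ one has $\theta>1.4\Lambda$, and on the side $|\xi|=\frac54$ one has $\theta<0.8\Lambda$. There are at least $\Lambda/20$ integers $j$ with
\[
[2\pi j,2\pi j+\pi]\subset[0.8\Lambda,1.4\Lambda].
\]
For these $j$, define the disjoint compact sets
\[
Q_j=\{\xi\in Q:\ F(\xi)\in Q,\ \theta(\xi)\in[2\pi j,2\pi j+\pi]\}.
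\]

Take any crossing and any such $j$. The crossing has a subpath on which $\theta$ stays in $[2\pi j,2\pi j+\pi]$ and runs from one end of this interval to the other. The image of this subpath lies in the half annulus $\{\im\xi\ge0,\ 0.7\le|\xi-1|\le1.3\}$. It joins a point with $|\xi|\ge1.7$ to a point with $|\xi|\le0.3$, so it contains a crossing. Thus every crossing has a subpath in $Q_j$ whose image is again a crossing.

By induction, every finite sequence of symbols $j$ is the itinerary of some point. By compactness, the set $\KK$ of points whose whole orbit stays in $\bigcup_jQ_j$ is compact and invariant, and it factors onto the full shift. Using \eqref{eq:d},
\[
h_{\rm top}(F|_\KK)\ \ge\ \log\frac{\Lambda}{20}=\frac{4b_*/3+o(1)}{\eps}=\frac{\sqrt3/4+o(1)}{\eps}.
\]

Let $\KK_\eps$ be the union of the orbits through $\KK$ and of their mirror images. It is compact, because $w_0\notin\KK$. Its quotient by the reflection is a suspension of $F|_\KK$ with return time at most $(2\ell+o(1))/\eps$. Hence
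\[
h_{\rm top}(\KK_\eps)\ge\frac{\sqrt3}{8\ell}+o(1).
\]

For the last assertions we use Katok's theorem \cite{Ka80}, \cite[Theorem S.5.9]{KH95}. It states that if a $C^2$ diffeomorphism of a compact surface has an ergodic invariant measure of positive entropy, then every neighborhood of the support of that measure contains a hyperbolic horseshoe. The map $F$ embeds a closed disc containing $Q$ in its interior, so it extends from this disc to a smooth diffeomorphism of the sphere. The variational principle provides a measure of positive entropy supported in $\KK$. So $F$ has a hyperbolic horseshoe, and the flow has transverse homoclinic orbits.

Finally, we argue as in \cite{Mo73}. A real analytic first integral is constant on a transitive horseshoe of the return map $F^2$, and hence on the stable manifolds of its points. These curves accumulate on one another. The integral is therefore constant on an open subset of the section, and then on the connected manifold $\MM_\eps$.
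\end{proof}

\subsection{Orbits that return to the dipole}

\begin{proof}[Proof of Corollary \ref{cor:return}]The orbit $X^-$ leaves the dipole through $z<0$ and crosses the equator at $W=\overline{w_0}$. This point depends continuously on $\eps$, by the bounds and the uniqueness in Proposition \ref{prop:exist}. Since $0<d\le\eps^{10}$, the orbit is reflected in $z>0$ as in the proof of Proposition \ref{prop:twist}.

At its turning point, $v=0$ and $|W|=1$. Follow $\arg W$ up to this point as in that proof, where now the integral in $v$ runs over $[0,1]$. We obtain a continuous function of $\eps$ equal to $(c_\Phi/2+o(1))\,\eps^{-1}d^{-4/3}$, which tends to infinity as $\eps\to0$. It is therefore a multiple of $\pi$ along a sequence $\eps_j\to0$. For these values $n=v=0$ at the turning point. The meridian velocity vanishes there, and by reversibility the orbit retraces its path to the dipole.
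\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:coef}}\label{app:coef}

The rational function $f(x)=x/(1-x^2)^2$ has derivative $(1+3x^2)/(1-x^2)^3$. Its critical points are $\pm i/\sqrt3$, $\pm1$ and $\infty$, and the corresponding critical values are $\pm ib_*$, $\infty$ and $0$. The inverse branch with $x(0)=0$ is regular at $T=0$. It continues along the rays from the origin to the whole slit plane, where it is odd and omits all the critical points. Together with \eqref{eq:rhoB}, this gives the first assertion.

As $T$ runs from $0$ to $ib_*$, the point $x$ runs along the imaginary axis to the simple critical point $i/\sqrt3$. Hence $x-i/\sqrt3$ is a holomorphic function of $\zeta^{1/2}$ with non-zero derivative at $0$. This gives the expansions at $ib_*$, with $\rho_0(ib_*)=(4/3)^{3/2}$.

As $T\to+\infty$ we have $x\to1$ and $(1-x^2)/\sqrt x=T^{-1/2}$. Hence $x$ is a holomorphic function of $T^{-1/2}$. Since $\rho_0^2B_0=\sqrt{1+3x^2}$, the expansions at infinity follow. They are all convergent Puiseux expansions, so they can be differentiated.

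From \eqref{eq:rhoB},
\[
\alpha=-\frac{\rho_0+2T\rho_0'}{a^2},\quad
\beta=\frac{B_0'}{a^2B_0},\quad
\gamma=\frac{(\rho_0^2B_0)'}{2a^2\rho_0^2B_0},\quad
k=\frac{\rho_0}{a^2}\left(3-\frac{2TB_0'}{B_0}\right),
\]
where all the functions are evaluated at $T=b/a^2$. The distance from $b$ to the slits is $\delta$, and $|T-b|\le\delta/10$ if $c$ is small. The table now follows from item 1, from parity and from conjugation symmetry. For $k$ at infinity we use the cancellation $3-2TB_0'/B_0=O(|T|^{-1/2})$. The bounds for the derivatives follow from Cauchy estimates, after decreasing $c$. \qed

\section{Proof of Lemma \ref{lem:lev}}\label{app:lev}

We look for $E_2=e^{y/\eps}g$, where $g$ is a bounded solution of
\[
g_1(y)=i\int_{y_-}^ye^{-2(y-t)/\eps}(Kg)_1\,dt,\qquad g_2(y)=1+i\int_{y_-}^y(Kg)_2\,dt .
\]
In the supremum norm, the integral operator has norm $O(\eta)$. Hence there is a solution $g=(0,1)+O(\eta)$, and it tends to $(0,1)$ as $y\to y_-$. In the same way, $E_1=e^{-y/\eps}g$ is obtained from
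\[
g_1(y)=1-i\int_y^{y_+}(Kg)_1\,dt,\qquad g_2(y)=-i\int_y^{y_+}e^{-2(t-y)/\eps}(Kg)_2\,dt .
\]
The Wronskian of $E_1$ and $E_2$ is $1+O(\eta)$, so they form a basis. \qed

\begin{thebibliography}{BCGS22}

\bibitem[AM90]{AM90} C.~J. Amick and J.~B. McLeod. A singular perturbation problem in needle crystals. \emph{Arch. Rational Mech. Anal.} 109, 1990.

\bibitem[AMY92]{AMY92} M.~A. Almeida, I.~C. Moreira and H.~Yoshida. On the non-integrability of the St\"ormer problem. \emph{J. Phys. A} 25, 1992.

\bibitem[BCGS22]{BCGS22} I.~Baldom\'a, M.~J. Capi\'nski, M.~Guardia and T.~M. Seara. Breakdown of heteroclinic connections in the analytic Hopf-Zero singularity: Rigorous computation of the Stokes constant. arXiv:2206.13840, 2022.

\bibitem[BCS13]{BCS13} I.~Baldom\'a, O.~Castej\'on and T.~M. Seara. Exponentially small heteroclinic breakdown in the generic Hopf-zero singularity. \emph{J. Dynam. Differential Equations} 25, 2013.

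\bibitem[BGLP26]{BGLP26} R.~Barrio, V.~Gelfreich, J.~T. L\'azaro and J.~R. Pacha. Singularly embedded solitons and Stokes phenomenon in the fifth order KdV equation. arXiv:2611.18102, 2026.

\bibitem[Bi84]{Bi84} T.~J. Birmingham. Pitch angle diffusion in the Jovian magnetodisc. \emph{J. Geophys. Res.} 89, 1984.

\bibitem[Br70]{Br70} M.~Braun. Particle motions in a magnetic field. \emph{J. Differential Equations} 8, 1970.

\bibitem[Br81]{Br81} M.~Braun. Mathematical remarks on the Van Allen radiation belt: a survey of old and new results. \emph{SIAM Rev.} 23, 1981.

\bibitem[BS08]{BS08} I.~Baldom\'a and T.~M. Seara. The inner equation for generic analytic unfoldings of the Hopf-zero singularity. \emph{Discrete Contin. Dyn. Syst. Ser. B} 10, 2008.

\bibitem[CRF78]{CRF78} R.~H. Cohen, G.~Rowlands and J.~H. Foote. Nonadiabaticity in mirror machines. \emph{Phys. Fluids} 21, 1978.

\bibitem[DF76]{DF76} A.~J. Dragt and J.~M. Finn. Insolubility of trapped particle motion in a magnetic dipole field. \emph{J. Geophys. Res.} 81, 1976.

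\bibitem[IKYI92]{IKYI92} V.~D. Il'in, S.~N. Kuznetsov, B.~Yu. Yushkov and I.~V. Il'in. Quasiadiabatic model of charged-particle motion in a dipole magnetic confinement system under conditions of dynamic chaos. \emph{JETP Lett.} 55, 1992.

\bibitem[Ka80]{Ka80} A.~Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51, 1980.

\bibitem[KH95]{KH95} A.~Katok and B.~Hasselblatt. \emph{Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A.~Katok and L.~Mendoza. Cambridge University Press, 1995.

\bibitem[KY01]{KY01} J.~Kennedy and J.~A. Yorke. Topological horseshoes. \emph{Trans. Amer. Math. Soc.} 353, 2001.

\bibitem[La84]{La84} V.~F. Lazutkin. Splitting of separatrices for the Chirikov standard map. Preprint VINITI 6372/84, 1984.

\bibitem[Mo73]{Mo73} J.~Moser. \emph{Stable and Random Motions in Dynamical Systems}. Princeton University Press, 1973.

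\bibitem[PZ04]{PZ04} D.~Papini and F.~Zanolin. Fixed points, periodic points, and coin-tossing sequences for mappings defined on two-dimensional cells. \emph{Fixed Point Theory Appl.}, 2004.

\bibitem[SK95]{SK95} A.~W. S\'aenz and M.~Kummer. Nonintegrability of the St\o rmer problem. \emph{Physica D} 86, 1995.

\bibitem[St55]{St55} C.~St\o rmer. \emph{The Polar Aurora}. Clarendon Press, Oxford, 1955.

\bibitem[Su94]{Su94} Yu.~B. Suris. On the complex separatrices of some standard-like maps. \emph{Nonlinearity} 7, 1994.

\end{thebibliography}
\end{document}
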